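\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\bT{\mathbb{T}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\sn[1]{[\![#1]\!]}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[On perfect mixing by flows of finite energy]
{On perfect mixing of diffusing scalars by incompressible flows of finite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the singular values of the solution operator of the advection-diffusion equation on the torus have the same logarithmic asymptotics as for the heat equation whenever the drift is divergence free and square integrable. Hence no flow of finite energy mixes all data, or even typical data, perfectly in finite time. On the other hand, every single datum is perfectly mixed in a prescribed time by a flow whose $L_{d}$-norm is bounded independently of the datum.
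\end{abstract}

\maketitle

\section{Introduction}

We study solutions with zero mean of the equation
\begin{equation}\label{eq}
\partial_{t}u+b\cdot Du=\Delta u,\qquad \Div b=0,
\end{equation}
on the torus $\bT^{d}$, $d\geq2$. The flow $b$ is said to mix $f=u(0)$ {\em perfectly\/} by time $T$ if $u(T)=0$. For bounded $b$ this forces $f=0$, by the classical backward uniqueness theorems (see \cite{AN}). We ask what happens if only the kinetic energy of $b$ is under control.

Without diffusion, bounded energy is enough for perfect mixing; see \cite{LLNMD} and the survey \cite{CCIM}. Stirring with prescribed energy in the presence of diffusion was investigated numerically by C.~Miles and C.~Doering \cite{MD}. Extending an argument of C.-C.~Poon \cite{Po}, they also proved double exponential lower bounds for solutions, but to do so they had to replace the energy constraint with a pointwise bound on $b$ or $Db$. K.~Rowan \cite{Ro} showed that the double exponential rate is attained by a particular solution with a bounded drift, and he raised the question of flows that act superexponentially on all data at once. Further recent work on bounded drifts can be found in \cite{AX} and \cite{KX}. We know of no published lower bound that assumes only finite energy. Note that $L_{2}$ in $(t,x)$ is a supercritical class for \eqref{eq} in every dimension.

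There are in fact two problems, which differ in the order of the quantifiers. The first is whether one flow of finite energy can mix all data perfectly. In the limit of vanishing diffusivity even a H\"older continuous flow can do this, as E.~Hess-Childs and K.~Rowan proved in \cite{HR}. Our main result says that with positive diffusivity it is impossible, and by a wide margin: the solution operator obeys Weyl's law. The proof follows whole subspaces of solutions rather than single ones. The advantage is that the drift then enters through Hilbert--Schmidt norms, and these involve nothing but its energy.

The second problem is whether a given datum can be mixed perfectly by a flow designed for it. In other words, is \eqref{eq} exactly null controllable with $b$ as the control? We show that it is, for every datum, and that the energy needed is bounded uniformly in the datum.

Our notation is as follows. We equip $\bT^{d}=\bR^{d}/(2\pi\bZ)^{d}$ with normalized Lebesgue measure and write $x=(x^{1},...,x^{d})$, $D_{j}=\partial/\partial x^{j}$, $Du=(D_{j}u)$. The coordinate vectors are $e_{1},...,e_{d}$. The balls $B_{r}=\{|x|<r\}$ with $r\leq3$ are also viewed as subsets of $\bT^{d}$. The norm and scalar product of $L_{2}(\bT^{d})$ are $\|\cdot\|$ and $(\cdot,\cdot)$, and $H$ is the subspace of functions with zero mean, complexified when convenient. The eigenvalues of $-\Delta$ in $H$ are $\lambda_{1}\leq\lambda_{2}\leq...$, so that $\lambda_{j}\sim c(d)j^{2/d}$. By $E_{\lambda}$ we denote the span of the eigenfunctions with $\lambda_{j}\leq\lambda$, and by $\|\cdot\|_{HS}$ the Hilbert--Schmidt norm. If $W$ is a linear operator and $V$ is a subspace with an orthonormal basis $f_{1},...,f_{n}$, we set
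$$
\vol(W|V)=\big(\det\big((Wf_{j},Wf_{k})\big)\big)^{1/2}.
$$
The letter $N$ stands for various constants.

\section{Main results and discussion}

Fix $T\in(0,\infty)$ and let $\cD$ be the space of divergence free vector fields of class $L_{2}((0,T)\times\bT^{d})$, with the $L_{2}$-norm. For $b\in\cD$ and $f\in H$ equation \eqref{eq} has exactly one weak solution
$$
u\in L_{\infty}((0,T),H)\cap L_{2}((0,T),W^{1}_{2})
$$
with $u(0)=f$ (see \cite{BCC}). Put $U_{b}f=u(T)$. We will see that $U_{b}$ is a compact contraction in $H$. Let $s_{1}(b)\geq s_{2}(b)\geq...$ be its singular values, defined by the min-max principle. For $b=0$ they are $e^{-T\lambda_{j}}$.

\begin{theorem}\label{thm1}
Let $b\in\cD$. Then $s_{j}(b)>0$ for all $j$ and
\begin{equation}\label{weyl}
\lim_{j\to\infty}\frac{1}{\lambda_{j}}\ln\frac{1}{s_{j}(b)}=T.
\end{equation}
Furthermore, the perfectly mixed data have zero density:
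\begin{equation}\label{dens}
\lim_{\lambda\to\infty}\frac{\dim(E_{\lambda}\cap\ker U_{b})}{\dim E_{\lambda}}=0.
\end{equation}
\end{theorem}

This yields lower bounds in which the flow is represented only by its energy.

\begin{corollary}\label{cor}
Let $M\in(0,\infty)$ and let $n\geq1$ be an integer.

(i) There is $c=c(d,T,M,n)>0$ such that $s_{n}(b)\geq c$ whenever $\|b\|_{\cD}\leq M$. In particular, the norm of $U_{b}$ is bounded away from zero.

(ii) Let $f$ be a centered Gaussian random element of $H$ with injective covariance operator. Then there is $N$, depending only on $d,T,M,n$, and the law of $f$, such that
$$
P(\|U_{b}f\|\leq\delta)\leq N\delta^{n}
$$
for all $\delta>0$ and all nonrandom $b$ with $\|b\|_{\cD}\leq M$.
\end{corollary}

Our second theorem shows that no particular datum enjoys such a bound if $M$ is large.

\begin{theorem}\label{thm2}
There is a constant $M=M(d,T)$ such that for any real $f\in H$ one can find $b\in\cD$ with
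$$
\sup_{t\leq T}\|b(t)\|_{L_{d}(\bT^{d})}\leq M,\qquad U_{b}f=0.
$$
\end{theorem}

\begin{remark}
The bounds of \cite{Po} and \cite{MD} hold for every solution but need a pointwise restriction on the drift. Theorem \ref{thm1} needs neither boundedness nor smallness. It applies, for instance, to the velocity of any Leray--Hopf solution of the Navier--Stokes equations. The price is a possible exceptional subspace of data, and by Theorem \ref{thm2} this cannot be avoided.
\end{remark}

\begin{remark}
For $d=2$ the constraint in Theorem \ref{thm2} is precisely bounded kinetic energy, and for $d\geq3$ it is stronger. By using the theorem on consecutive time intervals one can put any finite-dimensional subspace into $\ker U_{b}$. However, the least $\|b\|_{\cD}$ needed for $E_{\lambda}$ tends to infinity with $\lambda$. Otherwise Lemma \ref{lem-stab} below would produce a drift with $U_{b}=0$.
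\end{remark}

\begin{remark}
The constants in Corollary \ref{cor} and Theorem \ref{thm2} come from compactness arguments and are not explicit. We do not know whether Theorem \ref{thm1} survives for drifts summable to a power less than two, and we do not claim that the exponent $d$ in Theorem \ref{thm2} is the best possible.
\end{remark}

\section{Evolution of subspaces}

If $f$ is bounded, then so is $u$, by the maximum principle for mollified drifts. In that case $\partial_{t}u=\Div(Du-bu)\in L_{2}((0,T),W^{-1}_{2})$. Hence $u\in C([0,T],H)$ and
\begin{equation}\label{energy}
\|u(t)\|^{2}+2\int_{0}^{t}\|Du\|^{2}\,ds=\|f\|^{2}.
\end{equation}
By approximation both properties hold for all $f\in H$. Identity \eqref{energy} also holds for the Galerkin approximations, obtained by projecting the equation and the datum on $E_{L}$.

\begin{lemma}\label{lem-stab}
Let $b_{n}\to b$ weakly in $\cD$ and $f_{n}\to f$ weakly in $H$. Let $u_{n}$ be either the solutions corresponding to $b_{n},f_{n}$ or their Galerkin approximations in $E_{L_{n}}$, where $L_{n}\to\infty$. Then $u_{n}(T)\to U_{b}f$ strongly. In particular, $U_{b}$ is compact and $U_{b_{n}}\to U_{b}$ in the operator norm.
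\end{lemma}

\begin{proof}
By \eqref{energy} the $u_{n}$ are bounded in $L_{2}((0,T),W^{1}_{2})$ and the $b_{n}u_{n}$ are bounded in $L_{2}((0,T),L_{1})$. So the $\partial_{t}u_{n}$ are bounded in $L_{2}((0,T),W^{-k}_{2})$ for large $k$. By the Aubin--Lions lemma, along a subsequence, $u_{n}$ converges to some $u$ strongly in $L_{2}((0,T)\times\bT^{d})$, weakly in $H$ for every $t$, and strongly in $H$ for almost every $t$. Then $u$ is the solution corresponding to $b,f$. For almost all $t$
$$
\limsup_{n}\|u_{n}(T)\|\leq\lim_{n}\|u_{n}(t)\|=\|u(t)\|.
$$
Letting $t\uparrow T$ we see that the weak convergence of $u_{n}(T)$ is strong. The limit does not depend on the subsequence.
\end{proof}

The next lemma is the heart of the proof of Theorem \ref{thm1}. It combines the Dirichlet quotient computation of \cite{AN} with the trace formula for volumes, familiar from the theory of attractors \cite{CF}. A direction is discarded as soon as it starts escaping to high frequencies, and we count how often this happens.

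\begin{lemma}\label{lem-sub}
Let $A\geq0$ be a self-adjoint operator in a finite-dimensional Hilbert space, and let $E_{\lambda}$ be the span of its eigenvectors with eigenvalues at most $\lambda$. Take $\lambda>0$, $\varepsilon\in(0,1)$, and let $\Pi$ be the orthogonal projection on $E_{2\lambda}$. Let $R(t)$ be a square integrable operator-valued function such that $(1-\Pi)R(1-\Pi)$ is skew-adjoint. Set
$$
\rho^{2}=\|R\Pi\|_{HS}^{2}+\|\Pi R\|_{HS}^{2}
$$
and define $W$ by $W'=-(A+R)W$, $W(0)=1$. Then there is a subspace $V\subset E_{\lambda}$ such that
\begin{equation}\label{codim}
\dim V\geq\dim E_{\lambda}-\frac{10}{\varepsilon\lambda}\int_{0}^{T}\rho^{2}\,dt,
\end{equation}
\begin{equation}\label{volume}
\ln\vol(W(T)|V)\geq-T\tr\big(A|_{E_{(1+\varepsilon)\lambda}}\big)-2(\dim V)^{1/2}\int_{0}^{T}\rho\,dt.
\end{equation}
\end{lemma}

\begin{proof}
Let $m(s)$ equal $1$ for $s\leq\lambda$, equal $0$ for $s\geq(1+\varepsilon)\lambda$, and be linear in between. Write $m$ for $m(A)$. Given a subspace $V$ with a basis $f_{j}$, introduce the matrices
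$$
G=\big((Wf_{j},Wf_{k})\big),\qquad G_{m}=\big((mWf_{j},Wf_{k})\big).
$$
At each time $W(t)V$ has an orthonormal basis $w_{j}$ with $(mw_{j},w_{k})=\mu_{j}\delta_{jk}$. The numbers $\mu_{j}\in[0,1]$ are the eigenvalues of $G^{-1}G_{m}$. Therefore $Y=\sum_{j}(1-\mu_{j})$ is absolutely continuous. It does not depend on the basis of $V$, so when computing $Y'$ at a given time we may assume that $Wf_{j}=w_{j}$ at that time. This gives
\begin{equation}\label{Y}
Y'=2\sum_{j}\Re\big(r_{j},(A+R)w_{j}\big),\qquad r_{j}:=(m-\mu_{j})w_{j}.
\end{equation}

Suppose that all $\mu_{j}\geq1/2$, and drop the index $j$ for a moment. Choose $s_{0}$ with $m(s_{0})=\mu$. Since $m$ is nonincreasing with Lipschitz constant $(\varepsilon\lambda)^{-1}$ and $(r,w)=0$, we have
$$
(r,Aw)=(r,(A-s_{0})w)\leq-\varepsilon\lambda\|r\|^{2}.
$$
Next, $(1-\Pi)r=-\mu(1-\Pi)w$. Thus $\|(1-\Pi)w\|\leq\|r\|/\mu$ and, by skew-adjointness,
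$$
\Re(r,Rw)=\Re(r,R\Pi w)+\Re\big(R^{*}\Pi r,(1-\Pi)w\big)\leq h\|r\|,
$$
where
$$
h=\|R\Pi w\|+2\|R^{*}\Pi mw\|+\|R^{*}\Pi w\|.
$$
As the $w_{j}$ are orthonormal,
$$
\sum_{j}h_{j}^{2}\leq\big(\|R\Pi\|_{HS}+3\|\Pi R\|_{HS}\big)^{2}\leq10\rho^{2}.
$$
Now \eqref{Y} and $2h\|r\|-2\varepsilon\lambda\|r\|^{2}\leq h^{2}/(2\varepsilon\lambda)$ imply
\begin{equation}\label{Y2}
Y'\leq5(\varepsilon\lambda)^{-1}\rho^{2}.
\end{equation}

Start with $V=E_{\lambda}$, for which $Y(0)=0$. At the first time $t$ when some $\mu_{j}$ equals $1/2$, replace $V$ with the preimage under $W(t)$ of the span of those $w_{j}$ for which $\mu_{j}>1/2$. Continue in the same way up to time $T$. Each dimension lost lowers $Y$ by $1/2$, inequality \eqref{Y2} holds between the replacements, and $Y\geq0$. Hence the final subspace $V$ satisfies \eqref{codim}.

This subspace lies in all the previous ones, so that for it $\mu_{j}\geq1/2$ on the whole of $[0,T]$. As in \eqref{Y},
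$$
\tfrac12(\ln\det G_{m})'=-\sum_{j}\mu_{j}^{-1}\Re\big(mw_{j},(A+R)w_{j}\big).
$$
The vectors $\mu_{j}^{-1/2}m^{1/2}w_{j}$ are orthonormal and belong to $E_{(1+\varepsilon)\lambda}$. So the terms with $A$ in the sum add up to at most the trace in \eqref{volume}. The terms with $R$ add up to at most $2\sum_{j}\|R^{*}\Pi mw_{j}\|\leq2(\dim V)^{1/2}\rho$. For an orthonormal basis of $V$ we have $\det G_{m}(0)=1$ and $\det G_{m}(T)\leq\det G(T)$, and \eqref{volume} follows.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

Applied with $R=b\cdot D$, Lemma \ref{lem-sub} loses a fraction of $E_{\lambda}$ of order $\|b\|_{\cD}^{2}$, which is useless for large drifts. We first make $R$ small by conjugating with the exponential of an operator of order zero. This device is well known for Schr\"odinger equations with first-order terms (see \cite{Do}).

Let $\bar b(t)$ be the mean of $b(t)$. Passing to $u(t,x+\int_{0}^{t}\bar b\,ds)$ multiplies $U_{b}$ from the left by a unitary operator, so we may assume that $\bar b=0$.

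{\em Step 1. A seminorm\/}. Let $A=-\Delta$, $B=b\cdot D$, $K=(2\lambda)^{1/2}$, and let $\Pi$ be the projection on $E_{2\lambda}$. We identify operators in $H$ with their matrices in the basis $e^{i\xi\cdot x}$, $\xi\in\bZ^{d}\setminus\{0\}$. The matrix of $B$ is skew-adjoint. For operators $X$ depending on $t$ and $K$ set
$$
\sn{X}=\limsup_{K\to\infty}K^{-1-d/2}\Big(\int_{0}^{T}\big(\|X\Pi\|_{HS}^{2}+\|\Pi X\|_{HS}^{2}\big)\,dt\Big)^{1/2}.
$$
We write $X=O(K^{p})$ if the operator norm of $X$ is at most $NK^{p}$ for all $t$ and large $K$. The following three facts will be used.

(a) $\sn{B}\leq N(d)\|b\|_{\cD}$, because $\|\Pi B\|^{2}_{HS}=\|B\Pi\|_{HS}^{2}=\sum_{|\xi|\leq K}\|b\cdot\xi\|^{2}$.

(b) If $X=O(1)$, then $\sn{X}=0$, because the rank of $\Pi$ is at most $NK^{d}$.

(c) If $Y=O(1)$ commutes with $\Pi$, then $\sn{XY}+\sn{YX}\leq N\sn{X}$, where $N$ depends only on $Y$.

For a function $a(t,x,\theta)$, $\theta\in\bR^{d}$, define
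$$
\Op(a)e^{i\xi\cdot x}=a(t,x,\xi/K)e^{i\xi\cdot x}.
$$
For instance, $B=iK\Op(\theta\cdot b)$.

{\em Step 2. The conjugation\/}. Fix $\eta>0$. Take $b'\in\cD$ with $\|b-b'\|_{\cD}\leq\eta$ which is a finite sum $\sum_{k\ne0}b'_{k}(t)e^{ik\cdot x}$ with smooth coefficients, and put $B'=b'\cdot D$. There is a finite sum
$$
\psi=\sum_{k\neq0}\psi_{k}(t,\theta)e^{ik\cdot x},\qquad\psi_{k}\in C^{\infty}_{0}\big((0,T)\times(B_{1}\setminus\{0\})\big),
$$
such that
\begin{equation}\label{cob}
\|\theta\cdot b'+2\theta\cdot D\psi\|_{L_{2}((0,T)\times\bT^{d}\times B_{1})}\leq\eta.
\end{equation}
Indeed, $\theta\cdot k\ne0$ for almost all $\theta$, and one can take for $\psi_{k}$ the function $i\theta\cdot b'_{k}/(2\theta\cdot k)$ multiplied by a suitable cut-off function.

Set $\Psi=\Op(\psi)$ and $S=e^{\Psi}$. For large $K$ we have $\Psi=\Pi\Psi\Pi$. The operators $\Psi$, $S$, $S^{-1}$, $\partial_{t}S$ are $O(1)$, and $S(0)=S(T)=1$. The substitution $w=Su$ turns \eqref{eq} into $\partial_{t}w+(A+R)w=0$, where
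$$
R=SAS^{-1}-A+SBS^{-1}-(\partial_{t}S)S^{-1}.
$$
The block $(1-\Pi)R(1-\Pi)$ coincides with that of $B$ and is skew-adjoint. We claim that
\begin{equation}\label{small}
\sn{R}\leq N(d)\eta.
\end{equation}

If $a=\sum a_{k}(t,\theta)e^{ik\cdot x}$ is a finite sum with smooth coefficients, then
\begin{equation}\label{comm}
[\Psi,\Op(a)]=O(K^{-1}).
\end{equation}
To see this, observe that the commutator has a bounded number of nonzero diagonals, and that its entries are finite sums of the terms
$$
\psi_{l}\Big(t,\frac{\xi+k}{K}\Big)a_{k}\Big(t,\frac{\xi}{K}\Big)-a_{k}\Big(t,\frac{\xi+l}{K}\Big)\psi_{l}\Big(t,\frac{\xi}{K}\Big).
$$
A direct computation also gives
\begin{equation}\label{comm2}
[\Psi,A]=iK\Op(2\theta\cdot D\psi)+\Op(\Delta\psi).
\end{equation}
By \eqref{comm} and \eqref{comm2},
$$
SAS^{-1}-A-[\Psi,A]=\int_{0}^{1}(1-s)e^{s\Psi}[\Psi,[\Psi,A]]e^{-s\Psi}\,ds=O(1).
$$

Keep $\psi$ fixed and let $b''\in\cD$ be any other finite sum like $b'$. Then $[\Psi,b''\cdot D]=O(1)$ by \eqref{comm}. So (a)--(c) yield $\sn{\,[\Psi,B]\,}\leq N\|b-b''\|_{\cD}$ with $N$ independent of $b''$. Therefore $\sn{\,[\Psi,B]\,}=0$. Since
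$$
SBS^{-1}-B=\int_{0}^{1}e^{s\Psi}[\Psi,B]e^{-s\Psi}\,ds,
$$
we get $\sn{SBS^{-1}-B}=0$. Altogether,
$$
\sn{R}=\sn{B+[\Psi,A]}\leq\sn{B-B'}+\sn{X},\qquad X:=K\Op(\theta\cdot b'+2\theta\cdot D\psi).
$$
Let $l$ be the largest $|k|$ occurring in $b'$ and $\psi$. Both $\|X\Pi\|_{HS}^{2}$ and $\|\Pi X\|_{HS}^{2}$ are dominated by $\sum_{|\xi|\leq K+l}\|Xe^{i\xi\cdot x}\|^{2}$. After division by $K^{d+2}$ this is a Riemann sum in $\theta$. Hence $\sn{X}\leq2\eta$ by \eqref{cob}, and \eqref{small} is proved.

{\em Step 3. Volumes\/}. Fix $\varepsilon\in(0,1)$. For $L>2\lambda$ the operator $S$ preserves $E_{L}$. It turns the Galerkin system in $E_{L}$ into a system as in Lemma \ref{lem-sub}, with the compression of $R$ in place of $R$ and with the same solution operator at time $T$. By \eqref{small}, for large $\lambda$ and all such $L$,
$$
\int_{0}^{T}\rho^{2}\,dt\leq N(d)\eta^{2}\lambda^{1+d/2}.
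$$
Choose $\eta=\eta(d,\varepsilon)$ so small that the loss in \eqref{codim} is at most $\varepsilon\dim E_{\lambda}$. Then let $L\to\infty$ along a sequence for which the subspaces of $E_{\lambda}$ provided by the lemma converge. Owing to Lemma \ref{lem-stab}, for every large $\lambda$ we obtain $V\subset E_{\lambda}$ such that
\begin{equation}\label{main}
\dim V\geq(1-\varepsilon)\dim E_{\lambda},\qquad
\ln\vol(U_{b}|V)\geq-T\!\!\sum_{\lambda_{j}\leq(1+\varepsilon)\lambda}\!\!\lambda_{j}-N\lambda^{(d+1)/2},
\end{equation}
with $N$ independent of $\lambda$. In particular, $U_{b}$ is injective on $V$. This proves \eqref{dens} and the positivity of all $s_{j}=s_{j}(b)$.

Recall that $s_{1}\cdots s_{n}$ is the supremum of $\vol(U_{b}|V)$ over all $n$-dimensional $V$, and set $\Sigma_{n}=\sum_{j\leq n}\ln(1/s_{j})$. For a Galerkin system the logarithmic derivative of an $n$-dimensional volume is $-\sum_{j}(Aw_{j},w_{j})$ with orthonormal $w_{j}$, since $B$ is skew-adjoint. Passing to the limit we find that
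$$
\Sigma_{n}\geq T(\lambda_{1}+...+\lambda_{n}).
$$
On the other hand, $\Sigma_{n}$ is nondecreasing. Use \eqref{main} with the least $\lambda$ for which $(1-\varepsilon)\dim E_{\lambda}\geq n$, and let first $n\to\infty$ and then $\varepsilon\downarrow0$. The two estimates together give
$$
\Sigma_{n}\sim T(\lambda_{1}+...+\lambda_{n}).
$$
Finally, the sequence $\ln(1/s_{j})$ is nondecreasing. So $\ln(1/s_{n})$ lies between its averages over $(1-\varepsilon)n<j\leq n$ and over $n<j\leq(1+\varepsilon)n$. These are asymptotic to the corresponding averages of $T\lambda_{j}$, and \eqref{weyl} follows as $\varepsilon\downarrow0$. \qed

\medskip
{\bf Proof of Corollary \ref{cor}}. Balls in $\cD$ are weakly compact, and by Lemma \ref{lem-stab} the positive function $s_{n}(b)$ is weakly continuous on them. This proves (i).

Let $C$ be the covariance operator of $f$. The range of $C^{1/2}$ is dense, so $U_{b}C^{1/2}$ has infinite rank. As in (i), its $n$th singular value is at least some $c>0$ for $\|b\|_{\cD}\leq M$. Therefore $\|U_{b}f\|^{2}\geq c^{2}(\gamma_{1}^{2}+...+\gamma_{n}^{2})$ with independent standard normal $\gamma_{j}$, which implies (ii). \qed

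\section{A shrinking vortex}

We now turn to Theorem \ref{thm2}. The plan is to trap a solution in a stationary vortex and then to shrink the vortex to a point by Appell's transformation. This transformation also underlies L.~Escauriaza's example of backward nonuniqueness for the heat equation in narrow cones (see \cite{LS}). Take a parameter $\sigma\geq1$ and set
$$
a=d+2,\qquad\zeta=\sigma+i(\sigma^{2}+a)^{1/2},
$$
so that $\Re\zeta^{2}=-a$.

\begin{lemma}\label{lem-prof}
There are smooth functions $\ell$ (complex) and $\Omega$ (real) on $[0,\infty)$ such that
\begin{equation}\label{ric}
\ell'+\ell^{2}+\frac{d+1}{s}\,\ell=\zeta^{2}+i\Omega,
\end{equation}
$\ell(s)=-(1+i)s$ for small $s$, $\Omega(s)=0$ for large $s$, and, as $s\to\infty$,
\begin{equation}\label{asym}
\ell(s)\to-\zeta,\qquad\ell^{(k)}(s)\to0,\quad k\geq1.
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell_{0}$ be the logarithmic derivative of $s^{-d/2}K_{d/2}(\zeta s)$, where $K_{d/2}$ is the Macdonald function. By its standard asymptotic expansion, $\ell_{0}$ is defined for large $s$ and satisfies \eqref{asym}. It solves \eqref{ric} with $\Omega=0$. For $\ell=q+ip$ the real part of \eqref{ric} reads
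\begin{equation}\label{real}
p^{2}=q^{2}+q'+(d+1)q/s+a.
\end{equation}
Since $\Re\ell_{0}\to-\sigma$ and $\ell_{0}'\to0$, there is a smooth negative function $q$ on $(0,\infty)$ with $q'\geq-1$ which equals $-s$ for small $s$ and $\Re\ell_{0}$ for large $s$. Then $q\geq-s$, so the right-hand side of \eqref{real} is at least $q^{2}>0$. Let $p$ be its negative square root. We have $p=-s$ for small $s$ and $p=\Im\ell_{0}$ for large $s$. It remains to define $\Omega$ by the imaginary part of \eqref{ric}.
\end{proof}

For $t<0$ write $r=|x|$, $s=r/|t|$, $z=x^{1}+ix^{2}$, and introduce
$$
g(t,r)=|t|^{-a/2}\exp\Big(\frac{r^{2}/4+\zeta^{2}}{|t|}+\int_{0}^{s}\ell(s')\,ds'\Big),
$$
$$
b_{0}(t,x)=t^{-2}\Omega(s)\,(-x^{2},x^{1},0,...,0).
$$
Both are smooth in $(t,x)$. The field $b_{0}$ is divergence free, vanishes for $r\geq R_{0}|t|$ with some constant $R_{0}$, and satisfies $|b_{0}|\leq N/|t|$. Consequently, for small $|t|$ it is a field on $\bT^{d}$ and
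\begin{equation}\label{Ld}
\|b_{0}(t)\|_{L_{d}}\leq N(d,\sigma).
\end{equation}
We have
\begin{equation}\label{c}
c_{1}:=t^{2}\frac{\partial_{t}g}{g}=\frac{a|t|}{2}+\frac{r^{2}}{4}+r\ell+\zeta^{2},\qquad
c_{2}:=|t|\frac{\partial_{r}g}{g}=\frac r2+\ell.
\end{equation}
Also $\Delta(gz)=(\partial_{r}^{2}g+(d+1)r^{-1}\partial_{r}g)z$ and $b_{0}\cdot D(gz)=it^{-2}\Omega gz$. Together with \eqref{ric} these formulas show that $gz$ solves \eqref{eq} in $\bR^{d}$ with $b=b_{0}$. By \eqref{asym}, as $t\uparrow0$,
\begin{equation}\label{size}
|t|\ln|g(t,r)|\to r^{2}/4-a-\sigma r\quad\text{uniformly for}\quad r\leq2.
\end{equation}

Take a smooth $\chi(r)$ which equals $1$ for $r\leq1$ and $0$ for $r\geq2$, and define on $\bT^{d}$
$$
v=\chi\Re(gz),\qquad F=\partial_{t}v+b_{0}\cdot Dv-\Delta v.
$$
These functions are odd in $x$, so they have zero mean, and $F=0$ for $r\leq1$. Differentiation of $g$ only brings in powers of $1/|t|$. Hence \eqref{size} implies that $v$ and each of its derivatives tend to zero uniformly as $t\uparrow0$, and that
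\begin{equation}\label{err}
|F|\leq e^{-\sigma/|t|}\quad\text{for small}\quad|t|.
\end{equation}
For large $\sigma$ this error is much smaller than $v$ is near the vortex. That leaves room for removing it by a small change of the drift.

\section{Correcting the vortex}

We rely on two known observability inequalities.

(O1) (\cite{LR}, \cite{Mi}) For any ball $G\subset\bT^{d}$ there is a constant $N$ such that, if $\tau\in(0,1]$ and $\partial_{t}\phi+\Delta\phi=0$ in $[0,\tau)\times\bT^{d}$, then
$$
\|\phi(0)\|\leq e^{N/\tau}\|\phi\|_{L_{2}((0,\tau)\times G)}.
$$

(O2) (\cite{FI}, see also \cite{PW}) Let $B\subset\bR^{d}$ be a ball, $G\subset B$ a nonempty open set, and $|b|\leq M$. If $\partial_{t}\phi+b\cdot D\phi+\Delta\phi=0$ in $[0,1)\times B$ and $\phi=0$ on $\partial B$, then
$$
\|\phi(0)\|_{L_{2}(B)}\leq N(B,G,M)\|\phi\|_{L_{2}((0,1)\times G)}.
$$

If these equations have a right-hand side, the inequalities remain true, with larger constants, once its $L_{2}$-norm is added to the norm on the right. To see this, subtract the solution with zero terminal value.

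For $\varepsilon\in(0,1/4]$ and $h>0$ set
$$
t_{0}=-h,\qquad t_{1}=-\frac{h}{1+\varepsilon},\qquad I=[t_{0},t_{1}],\qquad\Lambda=\Lambda(h)=e^{\varepsilon\sigma/h}.
$$
Let $\cB$ be the set of divergence free $\beta\in C^{\infty}_{0}((t_{0},t_{1})\times\bT^{d})$ with $|\beta|\leq1$, and put
$$
\Theta(\varphi)=\sup_{\beta\in\cB}\int_{I}(\varphi,\beta\cdot Dv)\,dt.
$$

\begin{lemma}\label{lem-obs}
There is an integer $n_{0}=n_{0}(d)\geq1$ with the following property. If $\varepsilon\in(0,1/4]$, $\sigma\geq\sigma_{0}(d,\varepsilon)$, and $h\leq h_{0}(d,\varepsilon,\sigma)$, then every real solution $\varphi\in C(I,H)$ of
\begin{equation}\label{adj}
\partial_{t}\varphi+b_{0}\cdot D\varphi+\Delta\varphi=0
\end{equation}
satisfies
\begin{equation}\label{obs}
\|\varphi(t_{0})\|\leq\Lambda^{-1}\|\varphi(t_{1})\|+\Lambda^{n_{0}}\Theta(\varphi).
\end{equation}
\end{lemma}

The quantity $\Theta$ only sees the derivatives of $\varphi$ along the level sets of $v$. We recover the missing derivative by differentiating the equation, in the spirit of the algebraic solvability method of \cite{CL} and \cite{DL}.

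\begin{proof}
By homogeneity it suffices to assume that $\|\varphi(t_{1})\|\leq1$ and $\Theta(\varphi)\leq\Lambda^{-n_{0}}$, and to show that $\|\varphi(t_{0})\|\leq\Lambda^{-1}$. We suppose that $\varepsilon\sigma\geq a+1$. Below, the constants $N$ may depend on $d,\varepsilon,\sigma$, but not on $h$ or $\varphi$, and $h$ is always small enough.

Set $\delta=\Lambda^{-n_{0}/(d+6)}$. Call a quantity {\em moderate\/} if it is bounded by $\Lambda^{n}$, where $n$ depends only on $d$ and not on the choice of $n_{0}$. Call it {\em negligible\/} if it is $\delta$ times a moderate one. Any expression $Nh^{-k}$ is moderate. Split $I$ into four equal intervals and let $J$ be the second one. Its length is at least $\varepsilon h/5$.

{\em Step 1. Derivatives along the level sets\/}. We have $\|\varphi(t)\|\leq1$ on $I$. In the variables $t/h^{2}$, $x/h$ the drift in \eqref{adj} and its derivatives are bounded uniformly in $h$. By interior parabolic estimates, the derivatives of $\varphi$ in $(t,x)$ of order at most five are moderate on the first three quarters of $I$. Put
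$$
\gamma_{jk}=D_{j}v\,D_{k}\varphi-D_{k}v\,D_{j}\varphi.
$$
For $\psi\in C^{\infty}_{0}((t_{0},t_{1})\times\bT^{d})$ the field $e_{j}D_{k}\psi-e_{k}D_{j}\psi$ is divergence free, and integration by parts gives
$$
\Big|\int_{I}(\gamma_{jk},\psi)\,dt\Big|\leq\Lambda^{-n_{0}}\sup|D\psi|.
$$
Let $\partial^{\alpha}$ be a derivative in $(t,x)$ of order at most three, and take for $\psi$ the result of applying $\partial^{\alpha}$ to a mollifying kernel of radius $\delta$. We find that on $J\times\bT^{d}$ the mollification of $\partial^{\alpha}\gamma_{jk}$ is bounded by $N\Lambda^{-n_{0}}\delta^{-d-5}=N\delta$. It differs from $\partial^{\alpha}\gamma_{jk}$ by a negligible quantity. Thus $\gamma_{jk}$ and its derivatives of order at most three are negligible on $J\times\bT^{d}$.

{\em Step 2. New coordinates\/}. Take a large $R>R_{0}+2$, to be fixed depending only on $d,\sigma$, and consider the set
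$$
\cA=J\times\{Rh\leq|x|\leq\varepsilon\}.
$$
On $\cA$ we have $s\geq R$, $b_{0}=0$, and $\partial_{t}v=\Delta v$. Let $o(1)$ denote quantities that tend to zero uniformly on $\cA$ as $R\to\infty$ and $h\to0$, for fixed $\sigma$. Set $c_{3}=1/s$ and $\omega=\zeta-r/2$. By \eqref{asym} and \eqref{c}, where $r=|t|s$,
\begin{equation}\label{o}
c_{1}=\omega^{2}+o(1),\quad c_{2}=-\omega+o(1),\quad c_{3}=o(1),\quad\partial_{s}c_{j}=o(1),\quad\partial_{s}^{2}c_{j}=o(1).
\end{equation}
In particular, we may assume that $c_{3}+\Re c_{2}\leq-1/2$. Define $X=X(t,x)$ by
$$
X^{1}+iX^{2}=gz,\qquad X^{j}=|g|x^{j},\quad j\geq3.
$$
Then $X^{1}=v$, $|X|=r|g|$, and
\begin{equation}\label{mon}
\partial_{s}\ln|X|=c_{3}+\Re c_{2}\leq-1/2.
\end{equation}
On each sphere $|x|=r$ the map $x\to X$ is a rotation followed by a dilation. So \eqref{mon} shows that $(t,X)$ are coordinates on $\cA$, and that the Jacobian $|g|^{d}s(c_{3}+\Re c_{2})$ is at least $|g|^{d}$ in absolute value. By \eqref{size} and $\varepsilon\sigma\geq a+1$ we have $|g|\geq\Lambda^{-3}$ on $\cA$. It follows that the derivatives of order at most five of this change of variables and of its inverse are moderate.

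Let $\partial_{j}=\partial/\partial X^{j}$, and let $\partial_{0}$ be the derivative in $t$ for fixed $X$. Since $\partial_{1}v=1$, the function $|Dv|^{-1}$ is moderate. For $j\geq2$ we have $\partial_{j}=\xi\cdot D$ with a vector field $\xi$ orthogonal to $Dv$, so that
$$
\partial_{j}\varphi=|Dv|^{-2}\sum_{k,l}\xi^{l}\gamma_{kl}D_{k}v.
$$
By Step 1, the functions $\partial_{j}\varphi$, $j\geq2$, and their derivatives of order at most three are negligible on $\cA$.

{\em Step 3. The transversal derivative\/}. In the new coordinates \eqref{adj} says that
$$
\partial_{0}\varphi+\alpha_{1}\partial_{1}\varphi+\alpha_{2}\partial_{1}^{2}\varphi,\qquad\text{where}\quad\alpha_{1}=2\Delta v,\quad\alpha_{2}=|Dv|^{2},
$$
is a linear combination of $\partial_{j}\varphi$, $j\geq2$, and their first derivatives. The coefficients are moderate along with their first two derivatives. Applying $\partial_{2}$ once and twice we conclude that
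\begin{equation}\label{sys}
(\partial_{2}^{k}\alpha_{1})\,\partial_{1}\varphi+(\partial_{2}^{k}\alpha_{2})\,\partial_{1}^{2}\varphi\quad\text{is negligible for}\quad k=1,2.
\end{equation}

To find the determinant of this system, write $Z=X^{1}+iX^{2}$ and note that
$$
t^{2}\alpha_{1}=2\Re(c_{1}Z),\qquad
t^{2}\alpha_{2}=\big(\Re(c_{2}Z)\big)^{2}+2c_{3}X^{1}\Re(c_{2}Z)+c_{3}^{2}|X|^{2}.
$$
For fixed $t$ the $c_{j}$ are functions of $|X|$. By \eqref{o} and \eqref{mon} we have $|X|^{k}\partial_{2}^{k}c_{j}=o(1)$ for $k=1,2$. Therefore,
$$
t^{2}\partial_{2}\alpha_{1}=-2\Im(\omega^{2})+o(1),\qquad t^{2}|X|\,\partial_{2}^{2}\alpha_{1}=o(1),
$$
$$
t^{2}|\partial_{2}\alpha_{2}|\leq N|X|,\qquad t^{2}\partial_{2}^{2}\alpha_{2}=2(\Im\omega)^{2}+o(1),
$$
with $N$ independent of $R$. So $t^{4}$ times the determinant equals
$$
-8\Re\omega\,(\Im\omega)^{3}+o(1).
$$
Here $\Re\omega\geq1/2$ and $\Im\omega\geq1$. We fix $R$ so that, for small $h$, the determinant is at least one in absolute value. Then \eqref{sys} implies that $\partial_{1}\varphi$ is negligible, and hence so is $D\varphi$. We can now choose $n_{0}=n_{0}(d)$ so that
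\begin{equation}\label{grad}
|D\varphi|\leq\Lambda^{-3}\quad\text{on}\quad\cA.
\end{equation}

{\em Step 4. From the annulus to the torus\/}. Take a smooth $\chi_{0}(x)$ with unit integral and with support in $\{\varepsilon/2<|x|<\varepsilon\}$. On $J$ the derivative of $(\varphi,\chi_{0})$ equals $(D\varphi,D\chi_{0})$. Since $d\geq2$, any two points of the annulus are joined in it by a curve of bounded length. So \eqref{grad} provides a constant $c$ such that $\phi=\varphi-c$ satisfies
$$
|\phi|+|D\phi|\leq N\Lambda^{-3}\quad\text{on}\quad\cA.
$$
Let $t_{*}$ be the left end of $J$.

Multiply $\phi$ by a cut-off function which vanishes in $B_{\varepsilon/2}$ and equals one outside $B_{\varepsilon}$. On $J\times\bT^{d}$ the product solves the equation in (O1) with a right-hand side bounded by $N\Lambda^{-3}$. Using (O1) with $G=B_{\varepsilon/2}$ we get
$$
\|\phi(t_{*})\|_{L_{2}(\bT^{d}\setminus B_{\varepsilon})}\leq Ne^{N_{1}/h}\Lambda^{-3},
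$$
where $N_{1}=N_{1}(d,\varepsilon)$ does not depend on $\sigma$. We require that $\varepsilon\sigma_{0}\geq N_{1}$. Then the right-hand side is at most $N\Lambda^{-2}$.

Next pass to the variables $(t-t_{*})/h^{2}\in[0,1]$ and $y=x/h$, in which the drift is bounded independently of $h$. Multiply $\phi$ by a cut-off function which equals one for $|y|\leq R$ and zero for $|y|\geq2R$. Then (O2) with $G=\{R<|y|<2R\}$ gives $\|\phi(t_{*})\|_{L_{2}(B_{Rh})}\leq N\Lambda^{-3}$.

Since $\varphi$ has zero mean, these estimates combine into
$$
\|\varphi(t_{0})\|\leq\|\varphi(t_{*})\|\leq\|\phi(t_{*})\|\leq N\Lambda^{-2}\leq\Lambda^{-1},
$$
as required.
\end{proof}

From now on
$$
n_{1}=2n_{0}+1,\qquad\varepsilon=1/(2n_{1}),\qquad\sigma=\sigma_{0}(d,\varepsilon),
$$
so that $v$ and $b_{0}$ depend only on $d$. We remove the error $F$ by Newton's method, making one step on each of a sequence of time intervals. A scheme of this kind, in Fourier variables, is used in \cite{Ro}.

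\begin{lemma}\label{lem-loc}
There are $h_{1},M_{1}\in(0,\infty)$, depending only on $d$, with the following property. Let $h\leq h_{1}$ and let a real $f\in H$ satisfy
\begin{equation}\label{close}
\|f-v(-h)\|\leq\Lambda(h)^{-n_{1}}.
\end{equation}
Then there is a smooth divergence free $b$ on $[-h,0)\times\bT^{d}$ with $\|b(t)\|_{L_{d}}\leq M_{1}$ such that the solution of \eqref{eq} with $u(-h)=f$ tends to zero in $H$ as $t\uparrow0$.
\end{lemma}

\begin{proof}
Put $w_{0}=f-v(t_{0})$. For $\beta\in\Lambda^{n_{0}}\|w_{0}\|\cB$ let $w$ be the solution on $I$ of
$$
\partial_{t}w+b_{0}\cdot Dw-\Delta w=-\beta\cdot Dv,\qquad w(t_{0})=w_{0}.
$$
The values $w(t_{1})$ form a convex subset of $H$. If $\varphi$ solves \eqref{adj} and $\|\varphi(t_{1})\|=1$, then by \eqref{obs}
$$
\inf_{\beta}\,(w(t_{1}),\varphi(t_{1}))=(w_{0},\varphi(t_{0}))-\Lambda^{n_{0}}\|w_{0}\|\Theta(\varphi)\leq\Lambda^{-1}\|w_{0}\|.
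$$
By the separation theorem, the distance from this convex set to the origin is at most $\Lambda^{-1}\|w_{0}\|$. Choose $\beta$ for which $\|w(t_{1})\|\leq2\Lambda^{-1}\|w_{0}\|$. Note that $|\beta|\leq1$ by \eqref{close}. For small $h$ we have $|Dv|\leq1$, and the energy estimate gives
$$
\int_{I}\|Dw\|\,dt\leq\|w_{0}\|+\sup|\beta|\leq2\Lambda^{n_{0}}\|w_{0}\|.
$$

Let $u$ solve \eqref{eq} on $I$ with $b=b_{0}+\beta$ and $u(t_{0})=f$. The function $y=u-v-w$ vanishes at $t_{0}$ and satisfies
$$
\partial_{t}y+b\cdot Dy-\Delta y=-\beta\cdot Dw-F.
$$
By \eqref{err} we have $|F|\leq\Lambda^{-2n_{1}}$ on $I$. Hence, for small $h$,
\begin{align*}
\|u(t_{1})-v(t_{1})\|&\leq2\Lambda^{-1}\|w_{0}\|+2\Lambda^{2n_{0}}\|w_{0}\|^{2}+\Lambda^{-2n_{1}}\\
&\leq5\Lambda^{-n_{1}-1}\leq\Lambda^{-n_{1}-1/2}=\Lambda\big(h/(1+\varepsilon)\big)^{-n_{1}}.
\end{align*}
This is \eqref{close} with $u(t_{1})$ and $h/(1+\varepsilon)$ in place of $f$ and $h$. Repeating the construction we define $b$ on all of $[-h,0)$. Its $L_{d}$-norm is bounded owing to \eqref{Ld}. At the times $-h(1+\varepsilon)^{-k}$ both $u-v$ and $v$ tend to zero, and $\|u(t)\|$ is nonincreasing.
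\end{proof}

\section{Proof of Theorem \ref{thm2}}

Fix $h=\min(h_{1},T/4)$ and let $\Gamma$ be the set of positive multiples of those $f$ for which \eqref{close} holds with strict inequality. This is an open subset of the real space $H$. By linearity and Lemma \ref{lem-loc}, each element of $\Gamma$ can be perfectly mixed in time $h$, after which we put $b=0$. It remains to steer an arbitrary $f\neq0$ into $\Gamma$, in time at most $3T/4$, by a drift bounded by $N(d,T)$.

{\em Step 1. Lowering the frequency\/}. On $[0,T/4]$ take $b=0$, which makes the solution smooth and keeps it nonzero. So let $\|f\|=1$ and $\kappa=\|Df\|<\infty$. We claim that, if $\kappa\geq\kappa_{0}(d)$, then a drift with $|b|\leq1$ reduces the quotient $\|Du\|/\|u\|$ to at most $\kappa/2$ in time at most $2/\kappa$.

The frequencies $|\xi|\leq2\kappa$ carry at least $3/4$ of $\|f\|^{2}$. So for one of them $|\hat f(\xi)|\geq c\kappa^{-d/2}$, where $c=c(d)>0$. Let $\xi^{j}$ be a coordinate of $\xi$ with the largest absolute value, let $e\ne e_{j}$ be another coordinate vector, and set $k=\xi-e$. Since $|k\cdot e|\leq2|k^{j}|$ and $k^{j}\neq0$, there is a unit vector $\nu$ orthogonal to $k$ with $|\nu\cdot e|\geq1/3$. For $b=\nu\cos(k\cdot x+\vartheta)$ we have
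\begin{equation}\label{mode}
\frac{d}{dt}\hat u(e)+\hat u(e)=-\frac i2(\nu\cdot e)\big(e^{i\vartheta}\hat u(e-k)+e^{-i\vartheta}\hat u(\xi)\big).
\end{equation}
Choose $\vartheta$ so that at $t=0$ the right-hand side is at least $c\kappa^{-d/2}/6$ in absolute value. Its time derivative is bounded by $N\kappa^{2}$, so during the time $\tau=\kappa^{-d-2}$ it changes by at most $N\kappa^{-d}$. Replacing $\vartheta$ with $\vartheta+\pi$ reverses the sign of its initial value. For one of these two choices \eqref{mode} gives $|\hat u(\tau,e)|\geq\kappa^{-2d-2}$, provided $\kappa$ is large.

Now take $b=0$ for the time $1/\kappa$. At the end, for large $\kappa$,
$$
\|u\|^{2}\geq e^{-2/\kappa}\kappa^{-4d-4}\geq e^{-\kappa/4}.
$$
Splitting the spectrum of $-\Delta$ at $\kappa^{2}/8$ we obtain
$$
\|Du\|^{2}\leq\frac{\kappa^{2}}{8}\big(\|u\|^{2}+e^{-\kappa/4}\big)\leq\frac{\kappa^{2}}{4}\|u\|^{2},
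$$
which proves the claim.

Set $\kappa_{1}=\max(\kappa_{0},16/T)$ and repeat this procedure as long as the quotient exceeds $\kappa_{1}$. The total time spent is at most $4/\kappa_{1}\leq T/4$. After normalization we end up in the compact set
$$
\mathcal{K}=\{f\in H:\|f\|=1,\ \|Df\|\leq\kappa_{1}\}.
$$

{\em Step 2. What can be done in no time\/}. Write $f\leadsto f'$ if bounded divergence free drifts can bring $f$ arbitrarily close to $f'$ in arbitrarily short time. This relation is transitive, because the solution operators are contractions. If $f\leadsto f_{n}$ and $f_{n}\to f'$ weakly, then $f\leadsto f'$. Indeed, $e^{\tau\Delta}f_{n}\to e^{\tau\Delta}f'$ strongly for $\tau>0$, and $e^{\tau\Delta}f'\to f'$ as $\tau\downarrow0$.

If $\Phi$ is the time one map of a smooth divergence free field $\beta$, then $f\leadsto f\circ\Phi$. To see this, use the drift $-\beta/\tau$ during the time $\tau$. For smooth $f$ the solution differs from that of the transport equation by at most $N\tau$ in $H$, and general $f$ are treated by approximation.

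Fix $j$ and let $x'$ denote the coordinates other than $x^{j}$. What was just said applies to the shears $\Phi(x)=x+\phi(x')e_{j}$ with smooth $\phi$. By passing to the limit it also applies when $\phi$ is bounded and measurable. The choices $\phi=\pm x^{k}$, where $k\neq j$ and $x^{k}\in[0,2\pi)$, generate $SL_{d}(\bZ)$. So $f\leadsto f\circ\Phi$ for all $\Phi\in SL_{d}(\bZ)$.

Weak limits of rearrangements act as averaging operators (cf.~\cite{Sh}), and we need the following instance of this. Take smooth complex functions $a_{1}(x'),...,a_{L}(x')$. For small $c>0$
$$
p(x',y)=\frac{1}{2\pi}\Big(1+2c\Re\sum_{l=1}^{L}a_{l}(x')e^{-ily}\Big)
$$
is a positive probability density in $y\in[0,2\pi]$. Let $q(x',\cdot)$ be the inverse of its distribution function. Use the shears with $\phi_{n}(x')=q(x',\{nx^{k}/2\pi\})$, where $k\ne j$ and $\{\cdot\}$ is the fractional part. By periodic averaging, $f(x+\phi_{n}e_{j})$ converges weakly to $\int_{0}^{2\pi}f(x+ye_{j})p(x',y)\,dy$. Thus, for real $f=\sum_{l}f_{l}(x')e^{ilx^{j}}$,
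\begin{equation}\label{rule}
f\leadsto f_{0}+2c\Re\sum_{l=1}^{L}a_{l}f_{l}\,e^{ilx^{j}}.
\end{equation}

{\em Step 3. Reaching $\Gamma$\/}. Let $f\in\mathcal{K}$, and let
$$
P=2\Re\sum_{l=1}^{L}P_{l}\,e^{ilx^{2}}
$$
be a trigonometric polynomial, where the $P_{l}$ do not depend on $x^{2}$. We show that $f\leadsto cP$ for some $c>0$.

Applying an element of $SL_{d}(\bZ)$ we may assume that $\hat f(me_{1})\neq0$ for some $m\geq1$. Rule \eqref{rule} with $a_{l}=0$ and $j=2,...,d$ replaces $f$ with its average in $x^{2},...,x^{d}$. This is a function of $x^{1}$ with zero mean and nonzero $m$th coefficient. Then \eqref{rule} with $j=1$, a suitable $a_{m}$, and all other $a_{l}$ equal to zero leads to a positive multiple of
$$
2\Re\sum_{l=1}^{L}e^{imx^{1}}e^{ilx^{2}}.
$$
One more application, with $j=2$ and $a_{l}=e^{-imx^{1}}P_{l}$, leads to $cP$.

Next observe that $v(-h)=v_{1}\circ\Phi$, where $v_{1}=\chi(r)|g(-h,r)|\,x^{2}$ and $\Phi$ rotates $z$ through the angle $\pi/2+\arg g(-h,r)$ for $r\leq2$. If this angle is cut off between $r=2$ and $r=3$, then $\Phi$ is the time one map of a smooth divergence free field on $\bT^{d}$. The function $v_{1}$ is odd in $x^{2}$, so it can be approximated in $H$ by polynomials $P$ as above. For a good enough approximation $P\circ\Phi\in\Gamma$, and $f\leadsto cP\circ\Phi$.

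Since $\Gamma$ is open, a bounded drift steers $f$ into $\Gamma$ in time at most $T/4$. The same drift serves a neighborhood of $f$. Finitely many such neighborhoods cover $\mathcal{K}$, so the drifts needed are bounded by a constant depending only on $d$ and $T$. Together with Step 1 and Lemma \ref{lem-loc} this completes the proof. \qed

\end{document}
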